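\documentclass[a4paper,leqno,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
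\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cont}{\mathrm{C}}
\newcommand{\conto}{\mathrm{C}_0}
\newcommand{\contc}{\mathrm{C}_{\mathrm{c}}}
\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pack}{pack}

\begin{document}

\begin{center}
\textbf{\Large Arbitrary actions of amenable Lie groups\\[0.2em] and nuclear dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1em}
\noindent
\textbf{Abstract}.
We prove that the crossed product of a finite dimensional locally compact space by an arbitrary action of a connected amenable Lie group has finite nuclear dimension. Nothing is assumed about stabilisers or growth, and amenability cannot be dropped. The main step is a covering theorem: every open cover that is long enough along the orbits has a long refinement with a bounded number of colours. We give applications to boundary actions of closed subgroups of semisimple Lie groups and to point sets with symmetries.

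\section{Introduction}

The nuclear dimension of Winter and Zacharias \cite{WZ10} extends covering dimension to C*-algebras. Its finiteness is the regularity hypothesis in the classification of simple nuclear C*-algebras, and it is equally meaningful without simplicity. For a crossed product $\conto(X) \rtimes G$ one hopes for a bound in terms of $\dim X$ and $G$ alone. Such a bound has to cover all actions at once, including those in which fixed points, compact orbits and dense orbits accumulate on each other.

For discrete groups, Hirshberg and Wu obtained bounds of this kind for $\ZZ$ \cite{HW17} and then for finitely generated virtually nilpotent groups \cite{HW23}. Building on the latter work, Eckhardt and Wu treated the group C*-algebras of virtually polycyclic groups \cite{EW24}. Less is known for connected groups. Free flows were handled by Hirshberg, Szab\'o, Winter and Wu \cite{HSWW17}, and arbitrary flows by Hirshberg and Wu \cite{HW21}. Enstad, Favre and Raum \cite{EFR23} went beyond $\RR$ and proved finite nuclear dimension for free actions of connected Lie groups of polynomial growth. There are also estimates under a Rokhlin type hypothesis \cite{CFW26}, and for the group C*-algebras of simply connected nilpotent Lie groups \cite{BB17}. To our knowledge, the problem for arbitrary actions has remained open even for $\RR^2$ and for the $ax+b$ group.

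Our main theorem solves it for all connected amenable Lie groups.

\begin{theorem}\label{thm:main}
Let $G$ be an amenable Lie group with finitely many connected components. There is a constant $C$, depending only on $\dim G$, such that for every action of $G$ on a second countable locally compact space $X$ we have
\[
\dimnuc(\conto(X) \rtimes G) \leq C \cdot (\dim X + 1) - 1 .
\]
\end{theorem}

The proof allows twisted actions and virtually polycyclic component groups, see Theorem~\ref{thm:general}. Among Lie groups with finitely many components, the hypothesis is optimal.

\begin{corollary}\label{cor:characterisation}
A Lie group $G$ with finitely many connected components is amenable if and only if $\conto(X) \rtimes G$ has finite nuclear dimension for every action on a finite dimensional, second countable, locally compact space $X$.
\end{corollary}

Stabilisers and exponential growth occur together in the action of a minimal parabolic subgroup on a homogeneous space of a semisimple group. This leads to the following application, in which $\Gamma$ can be any discrete subgroup and $X$ can be a point.

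\begin{corollary}\label{cor:boundary}
Let $G$ be a connected semisimple Lie group with finite centre, $P$ a minimal parabolic subgroup and $\Gamma \leq G$ a closed subgroup. For every action of $\Gamma$ on a finite dimensional, second countable, locally compact space $X$, the crossed product $\conto(G/P \times X) \rtimes \Gamma$ has finite nuclear dimension.
\end{corollary}

Our starting point is the method of \cite{EFR23}, which goes back to Bartels--L\"uck--Reich \cite{BLR08} and Kasprowski--R\"uping \cite{KR17}. One selects tubes over slices greedily, bounds their overlap by a packing estimate in the group, and removes boundary effects by induction on the dimension of the slices. The resulting covers give F{\o}lner partitions of unity. For actions with stabilisers there are no tubes in the sense of \cite{EFR23}, and for groups of exponential growth the packing estimate fails. We deal with this in three steps.

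\begin{itemize}
\item We ask tubes only to refine a given long cover, and not to trivialise the action. In this form the greedy selection works for every action of every Lie group, with a number of colours controlled by a packing number (Proposition~\ref{prop:packing}).

\item We apply this result twice to a normal subgroup $N$ that is abelian or compact. One application shows that the asymptotically $N$-invariant functions give rise to a finite dimensional $G/N$-space. The other transfers the covering problem to that space. Induction yields the covering theorem, Theorem~\ref{thm:covering}. Passing along a normal series by bounded packing is inspired by the work of Conley, Jackson, Marks, Seward and Tucker-Drob on free Borel actions \cite{CJMST23}. The dimension bound is analogous to the one for Higson coronas in \cite{DKU98}.

\item We bound the nuclear dimension of a crossed product in terms of the crossed products by subgroups of stabilisers (Theorem~\ref{thm:estimate}). The use of two covers, one of the space and one of each orbit, is taken from \cite{HW23}. For discrete groups one can exploit that a finite set generates only finitely many subgroups. We replace this finiteness by compactness of the Chabauty space.
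\end{itemize}

A second induction, with the theorem of Eckhardt and Wu as its base case, controls the contribution of the stabilisers.

\section{Preliminaries}

Groups and locally compact spaces are Hausdorff and second countable, and actions are continuous. Crossed products are full. We write $G_x$ for the stabiliser of $x$ and $(g \cdot f)(x) = f(g^{-1}x)$.

\subsection{Dimension theory}

We use the following facts on separable metrisable spaces, see \cite[Chapter~1]{Eng78}. Dimension does not increase on passing to a subspace. A countable union of closed subspaces of dimension at most $k$ has dimension at most $k$; in particular, the one-point compactification $X^+$ of a non-empty locally compact space $X$ has the same dimension as $X$. A space has dimension at most $k \geq 0$ if and only if it has a countable base of sets whose boundaries have dimension at most $k-1$. In a space of dimension at most $0$, every neighbourhood of a closed set contains a clopen neighbourhood of that set.

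\subsection{Nuclear dimension}

We abbreviate ``completely positive contractive'' to c.p.c. A C*-algebra $B$ satisfies $\dimnuc B \leq d$ if for every finite $\cF \subseteq B$ and $\veps > 0$ there are a finite dimensional C*-algebra $F = F^{(0)} \oplus \dots \oplus F^{(d)}$, a c.p.c.\ map $\psi \colon B \to F$ and c.p.c.\ order zero maps $\vphi^{(j)} \colon F^{(j)} \to B$ such that $\vphi = \sum_j \vphi^{(j)}$ satisfies $\|\vphi\psi(b) - b\| < \veps$ for $b \in \cF$. It suffices to take $\cF$ from a set with dense linear span. Nuclear dimension does not increase on passing to quotients or hereditary subalgebras, and it is invariant under Morita equivalence of separable C*-algebras \cite[Section~2]{WZ10}.

The next lemma records two standard consequences of the projectivity of cones over finite dimensional C*-algebras, see \cite[Section~2]{KW04} and \cite{WZ10}.

\begin{lemma}\label{lem:order-zero}
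Let $F$ be a finite dimensional C*-algebra with a fixed system of matrix units.
\begin{enumerate}
\item Every c.p.c.\ order zero map from $F$ to a quotient of a C*-algebra $B$ lifts to a c.p.c.\ order zero map $F \to B$.
\item For every $\veps > 0$ there is $\delta > 0$ with the following property. Let $\vphi \colon F \to B$ be c.p.c.\ of order zero, and let $f$ be a positive contractive multiplier of $B$ with $\|[f, \vphi(e)]\| \leq \delta$ for all matrix units $e$. Then $f \vphi(\cdot) f$ is within $\veps$ of a c.p.c.\ order zero map with values in the C*-algebra generated by $f\vphi(F)f$.
\end{enumerate}
\end{lemma}

\subsection{Crossed products of fields}\label{sec:fields}

We refer to \cite{Wil07} for this subsection. Let $X$ be a compact $G$-space. A \emph{$G$-$\cont(X)$-algebra} is a separable C*-algebra $A$ with a $G$-action and an equivariant unital $*$-homomorphism from $\cont(X)$ to the centre of its multiplier algebra. Its fibres are denoted by $A_x$. The function $x \mapsto \|a_x\|$ is upper semicontinuous for every $a \in A$. For $b \in \contc(G,A) \subseteq A \rtimes G$ and $f, f' \in \cont(X)$ we have
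\begin{equation}\label{eq:multiplier}
(f b f')(g) = f \, (g \cdot f') \, b(g), \qquad \|b\| \leq \|b\|_1 := \int_G \|b(g)\| \, \mathrm{d}g .
\end{equation}

Given an equivariant map $Z \to X$ from a locally compact $G$-space, we write $A_Z = \conto(Z) \otimes_{\cont(X)} A$ for the pullback. There is a canonical non-degenerate $*$-homomorphism $\pi_Z$ from $A \rtimes G$ to the multiplier algebra of $A_Z \rtimes G$. If $H \leq G_x$ is closed and $G/H \to X$ is the map $gH \mapsto gx$, then Green's imprimitivity theorem says that $A_{G/H} \rtimes G$ is Morita equivalent to $A_x \rtimes H$. An orbit $O = Gx$ always carries the topology of $G/G_x$. On compact subsets of $O$ this agrees with the topology induced from $X$.

\subsection{Lie groups of polycyclic type}

Our inductions pass through disconnected groups, so we work in the following class.

\begin{definition}
A Lie group $G$ has \emph{polycyclic type} if its identity component $G^0$ is amenable and $G/G^0$ is virtually polycyclic. We write $h(G)$ for the Hirsch length of $G/G^0$ and put $\ell(G) = \dim G + h(G)$.
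\end{definition}

Recall that a connected Lie group is amenable if and only if its quotient by the solvable radical is compact \cite[Theorem~3.8]{Pat88}.

\begin{lemma}\label{lem:structure}
Let $G$ be a Lie group of polycyclic type.
\begin{enumerate}
\item If $\dim G > 0$, then $G$ has a closed connected normal subgroup $N \neq \{e\}$ that is compact or a vector group. If $G$ is discrete and infinite, it has a normal subgroup $N \cong \ZZ^k$ with $k \geq 1$. In both cases $G/N$ has polycyclic type and $\ell(G/N) < \ell(G)$.
\item Every closed subgroup $H \leq G$ has polycyclic type, and $h(H) \leq \ell(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $G^0 \neq \{e\}$ has trivial radical, take $N = G^0$. If the radical is non-trivial, the closure of the last non-trivial term of its derived series is a connected abelian normal subgroup of $G$. Take its maximal torus if that is non-trivial, and the whole subgroup otherwise. The discrete case is classical \cite[Chapter~1]{Seg83}. The last assertion follows from additivity of dimension and Hirsch length.

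(2) The group $H^0$ is amenable, and $H/(H \cap G^0)$ embeds into $G/G^0$. So we may assume that $G$ is connected, and we have to show that $H/H^0$ is virtually polycyclic of Hirsch length at most $\dim G$. Let $S$ be a Levi subgroup of $H^0$. It is compact, and we let $Z$ be its centraliser in $H$. Levi subgroups are conjugate and $\mathrm{Out}(S)$ is finite, so $H^0 Z$ has finite index in $H$. Moreover $Z^0$ is solvable. By Auslander's theorem \cite[Theorem~8.24]{Rag72}, the closure of the image of $Z$ in the compact group $G/\mathrm{Rad}(G)$ has solvable identity component. Hence a finite index subgroup of $Z$ is closed in a connected solvable Lie subgroup $G_1 \leq G$. By Mostow's theorem \cite[Chapter~III]{Rag72}, the component group of a closed subgroup of $G_1$ is polycyclic of Hirsch length at most $\dim G_1$.
\end{proof}

\section{Slices in the presence of stabilisers}

In this section $G$ is any Lie group and $X$ is a compact $G$-space. Let $\fg_x$ be the Lie algebra of $G_x$, and let $X^{(m)}$ be the set of points whose orbit has dimension $m$. If $x_k \to x$, then every limit of elements $\zeta_k \in \fg_{x_k}$ lies in $\fg_x$. Hence $X^{(0)} \cup \dots \cup X^{(m)}$ is closed, $X^{(m)}$ is locally compact, and $x \mapsto \fg_x$ is continuous on $X^{(m)}$.

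\begin{definition}\label{def:slice}
A \emph{slice} in $X^{(m)}$ is a locally compact subset $S \subseteq X^{(m)}$ such that
\begin{enumerate}
\item $US'$ is open in $X^{(m)}$ whenever $U \subseteq G$ and $S' \subseteq S$ are open, and
\item there is an identity neighbourhood $U_S \subseteq G$ such that $g \in U_S$ and $y, gy \in S$ imply $gy = y$.
\end{enumerate}
\end{definition}

Open subsets of slices are slices.

\subsection{Existence}

\begin{lemma}\label{lem:slices}
Every $x \in X^{(m)}$ lies in a slice.
\end{lemma}

\begin{proof}
Choose a linear complement $\fm$ of $\fg_x$ in $\fg$. The map $\xi \mapsto \exp(\xi)x$ on $\fm$ is a chart of the orbit near $x$. By Tietze's theorem there is a continuous map $\Phi_0 \colon X \to \fm$ with $\Phi_0(\exp(\xi)x) = \xi$ for small $\xi$. Put
\[
\Phi(y) = \int_G \beta(g) \Phi_0(g^{-1}y) \, \mathrm{d}g ,
\]
where $\beta$ is a smooth probability density supported near $e$. Then $g \mapsto \Phi(gy)$ is smooth, with derivatives jointly continuous in $(g,y)$. If $\supp \beta$ is small enough, the derivative of $\xi \mapsto \Phi(\exp(\xi)x)$ at $0 \in \fm$ is invertible.

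By the inverse function theorem with parameters, there are a ball $\fm_0 \subseteq \fm$ around $0$ and an open neighbourhood $W$ of $x$ such that for every $y \in W$ the equation $\Phi(\exp(\xi)y) = \Phi(x)$ has a unique solution $\xi(y) \in \fm_0$, which depends continuously on $y$. Let
\[
S = \{ y \in W \cap X^{(m)} \mid \Phi(y) = \Phi(x) \} .
\]
If $y \in X^{(m)}$ tends to $s \in S$, then $\xi(y) \to 0$, and $\exp(\xi(y))y$ eventually lies in $S$ and tends to $s$. This gives property (1).

Since $\fg_y$ is continuous in $y \in X^{(m)}$, we can shrink $W$ and find an identity neighbourhood $U_S$ contained in $\exp(\fm_0)\exp(\fg_y)$ for all $y \in W \cap X^{(m)}$. If $g \in U_S$ and $y, gy \in S$, then $gy = \exp(\xi)y$ for some $\xi \in \fm_0$, and uniqueness forces $\xi = 0$.
\end{proof}

\subsection{Dimension reduction}

The next lemma takes the place of the induction on the dimension of slices in \cite{KR17} and \cite[Section~4]{EFR23}.

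\begin{lemma}\label{lem:decomposition}
Assume that $\dim X \leq n$, and let $S_1, \dots, S_t$ be slices in $X^{(m)}$. Then $X^{(m)}$ is a union of $G$-invariant subsets $X_0, \dots, X_n$ with $\dim(X_l \cap S_i) \leq 0$ for all $l$ and $i$.
\end{lemma}

\begin{proof}
Let $Z \subseteq X^{(m)}$ be invariant with $\dim(Z \cap S_i) \leq k$ for all $i$. It suffices to find an invariant subset $Z' \subseteq Z$ such that $\dim(Z' \cap S_i) \leq k-1$ and $\dim((Z \setminus Z') \cap S_i) \leq 0$ for all $i$.

For each $i$, choose a countable base of $Z \cap S_i$ whose members have boundaries $\partial_{i,\nu}$ of dimension at most $k-1$, taken in $Z \cap S_i$. Let $Z' = \bigcup_{i,\nu} G\partial_{i,\nu}$. Then $(Z \setminus Z') \cap S_i$ has a base of clopen sets.

Let $C \subseteq S_i$, $C' \subseteq S_j$ and $K \subseteq G$ be compact, with $K^{-1}K \subseteq U_{S_i}$ and $KK^{-1} \subseteq U_{S_j}$. The relation $\{(c,c') \in C \times C' \mid c' \in Kc\}$ is compact, and both of its projections are injective by Definition~\ref{def:slice}(2). So it is the graph of a homeomorphism between compact sets, and this homeomorphism respects $Z$. Hence $K(\partial_{i,\nu} \cap C) \cap C'$ is closed in $Z \cap S_j$ and has dimension at most $k-1$. Countably many sets of this form have union $Z' \cap S_j$, which therefore has dimension at most $k-1$.
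\end{proof}

\section{Long covers}

\begin{definition}
Let $X$ be a compact $G$-space, $\cV$ an open cover of $X$ and $K \subseteq G$ compact. We call $\cV$ \emph{$K$-long} if every set $Kx$ is contained in a member of $\cV$. A \emph{$K$-separated refinement of $\cV$ with $D$ colours} is a finite cover of $X$ by compact sets $C_i$, each labelled by one of $D$ colours, such that
\begin{enumerate}
\item every tube $KC_i$ is contained in a member of $\cV$, and
\item $KC_i \cap KC_j = \emptyset$ whenever $i \neq j$ have the same colour.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:enlarge}
Both conditions persist if the $C_i$ are replaced by small compact neighbourhoods. So we may always assume that $C_i = \supp u_i$ for continuous functions $u_i \colon X \to [0,1]$ with $\max_i u_i = 1$.
\end{remark}

Put $c_0 = 1$ and $c_\ell = (\ell+1) 2^{24\ell} c_{\ell-1}$. We have not tried to optimise these constants.

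\begin{theorem}\label{thm:covering}
Let $G$ be a Lie group of polycyclic type with $\ell(G) \leq \ell$. For every $n \geq 0$ and every compact $K \subseteq G$ there is a compact $L \subseteq G$ with the following property. Every $L$-long open cover of a compact $G$-space of dimension at most $n$ has a $K$-separated refinement with $c_\ell (n+1)$ colours.
\end{theorem}

It will be essential that $L$ depends neither on the space nor on the cover.

\subsection{Greedy selection of tubes}

For a compact symmetric identity neighbourhood $F \subseteq G$, let $\pack(F)$ be the largest cardinality of a subset of $F^9$ in which any two distinct elements $g, g'$ satisfy $g'g^{-1} \notin F$. This number is finite. The following proposition is our version of \cite[Theorem~4.2]{EFR23}.

\begin{proposition}\label{prop:packing}
Let $G$ be a Lie group and $X$ a compact $G$-space with $\dim X \leq n$. Every $F^4$-long open cover $\cV$ of $X$ has an $F$-separated refinement with $(\dim G + 1)(n+1)\pack(F)$ colours.
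\end{proposition}

\begin{proof}
Write $D = \pack(F)$. Call a finite family of pairwise disjoint open subsets of $X$ \emph{good} if each of them lies in a member of $\cV$. Its \emph{core} is the union of the open sets $\{y \mid Fy \subseteq U\}$, where $U$ runs through the family. It suffices to cover $X$ by the cores of $(\dim G+1)(n+1)D$ good families, since we can then shrink the resulting finite open cover to a closed one.

We show that every compact $Z \subseteq X^{(m)}$ is covered by the cores of $(n+1)D$ good families. This is enough. Indeed, once $X^{(0)} \cup \dots \cup X^{(m-1)}$ is covered by cores, the uncovered part of $X^{(m)}$ is compact.

By Lemma~\ref{lem:slices} and compactness, there are slices $S_1, \dots, S_t$, sets $V_i \in \cV$ with $F^4 S_i \subseteq V_i$, and compact sets $C_i \subseteq S_i$ with $Z \subseteq \bigcup_i FC_i$. Let $X_0, \dots, X_n$ be as in Lemma~\ref{lem:decomposition}, and fix $l$. We will cover $Z \cap X_l$ by $D$ cores.

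Choose a clopen subset $P_i$ of $X_l \cap S_i$ that contains $X_l \cap C_i$ and lies in a compact subset of $S_i$. Then $P_i$ is closed in $X_l$. Let $B$ be clopen in $P_j$ and $a \geq 1$. Since $X_l$ is invariant, $F^aB$ is closed in $X_l$, and $F^aF^\circ B$ is open in $X_l$ by Definition~\ref{def:slice}(1). As $\dim P_i \leq 0$, we can choose a clopen subset $[B]^a_i$ of $P_i$ with
\[
F^aB \cap P_i \subseteq [B]^a_i \subseteq F^{a+1}B .
\]
For $1 \leq r \leq D$ and $1 \leq i \leq t$, define clopen sets $B_{r,i} \subseteq P_i$ recursively, in lexicographic order, by
\[
B_{r,i} = P_i \setminus \Big( \bigcup_{r' < r} \bigcup_{j} [B_{r',j}]^1_i \; \cup \; \bigcup_{j < i} [B_{r,j}]^8_i \Big) .
\]

We claim that every $y \in P_i$ lies in some $F^2B_{r,j}$. Suppose not. Then for each $r$ the point $y$ is neither in $B_{r,i}$ nor in any $[B_{r',j}]^1_i$, so it lies in some $[B_{r,j}]^8_i$. Hence there is $y_r \in F^9y \cap \bigcup_j B_{r,j}$. By construction $y_r \notin Fy_{r'}$ for $r' < r$, and by assumption $y \notin Fy_r$. Writing $y_r = g_r y$ with $g_r \in F^9$, the $D+1$ elements $e, g_1, \dots, g_D$ contradict the definition of $D$.

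For fixed $r$, the sets $F^4B_{r,j}$ are pairwise disjoint and closed in $X_l$. Since $X$ is metrisable, they have pairwise disjoint open neighbourhoods $U_{r,j}$ in $X$: take the points that are strictly closer to one of the sets than to all others. Intersecting $U_{r,j}$ with $V_j$, we obtain a good family for each $r$. Finally, every $y \in Z \cap X_l$ lies in some $FP_i$, so that $Fy \subseteq F^4B_{r,j} \subseteq U_{r,j}$ for some $r$ and $j$.
\end{proof}

\subsection{Boxes along a normal subgroup}\label{sec:boxes}

Let $G$ have polycyclic type with $1 \leq \ell(G) \leq \ell$, and let $N$ be as in Lemma~\ref{lem:structure}(1). Put $Q = G/N$, and write $\dot K$ for the image of $K \subseteq G$ in $Q$. For $a \in N$, let $\|a\|$ be the maximum norm if $N$ is $\RR^k$ or $\ZZ^k$. If $N$ is compact, put $\|a\| = 0$ and $k = 0$. Let $N_r = \{a \in N \mid \|a\| \leq r\}$.

For a compact symmetric identity neighbourhood $K \subseteq G$, let $\lambda(K) \geq 1$ be the least number with $\|gag^{-1}\| \leq \lambda(K)\|a\|$ for all $g \in K$ and $a \in N$. Consider the symmetric box
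\[
E(K,r) = KN_r \cup N_rK .
\]
Moving the factors from $K$ to the left gives
\begin{equation}\label{eq:box-powers}
E(K,r)^j \subseteq K^j N_{j\lambda(K)^j r} .
\end{equation}

\begin{lemma}\label{lem:boxes}
For every $K$, the numbers $\pack(E(K,r)^2)$ with $r \in \NN$ are bounded. There are arbitrarily small $K$ for which they are at most $2^{24\ell}$ for all large $r$.
\end{lemma}

\begin{proof}
Write $E = E(K,r)$ and $\lambda = \lambda(K)$, and let $\mu$ denote left Haar measures. If $g, g' \in E^{18}$ and $g'g^{-1} \notin E^2$, then $g^{-1}E$ and $g'^{-1}E$ are disjoint subsets of $E^{19}$. So $\pack(E^2) \leq \mu_G(E^{19})/\mu_G(E)$. Choose $r_0$ with $K^{38} \cap N \subseteq N_{r_0}$. By \eqref{eq:box-powers} and Weil's formula,
\[
\frac{\mu_G(E^{19})}{\mu_G(E)}
\leq
\frac{\mu_Q(\dot K^{19})}{\mu_Q(\dot K)} \cdot \frac{\mu_N(N_{19\lambda^{19}r + r_0})}{\mu_N(N_r)} .
\]
The last factor converges to $(19\lambda^{19})^k$ as $r \to \infty$, which proves the first assertion. If $K$ is the exponential image of a small Euclidean ball, then $\lambda \leq 2$ and the first factor is at most $21^{\dim Q}$. Since $k + \dim Q \leq \ell$ and $19 \cdot 2^{19} < 2^{24}$, the second assertion follows.
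\end{proof}

We also need to spread functions along boxes. Let $\theta \colon G \to [0,1]$ be continuous and supported in $K$. For a continuous function $u \colon X \to [0,1]$ on a compact $G$-space, put
\[
u^{\theta,r}(y) = \max_{g \in G,\, a \in N} \theta(g) \big(1 - \|a\|/r\big)_+ \, u\big((ga)^{-1}y\big) .
\]
This function is continuous and satisfies
\begin{equation}\label{eq:spread-support}
\supp u^{\theta,r} \subseteq E(K,r) \supp u , \qquad u^{\theta,r}(gy) \geq \theta(g)u(y) .
\end{equation}
For $g \in G$ and $b \in N$ we have
\begin{equation}\label{eq:spread-invariance}
\|g \cdot u^{\theta,r} - u^{\theta,r}\| \leq \|g \cdot \theta - \theta\| ,
\qquad
\|b \cdot u^{\theta,r} - u^{\theta,r}\| \leq \lambda(K)\|b\|/r .
\end{equation}
The second inequality follows from $bga = g(g^{-1}bg)a$.

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:covering}]
We argue by induction on $\ell$. If $G$ is finite, Proposition~\ref{prop:packing} with $F = G$ gives the result. Otherwise we use the notation of Section~\ref{sec:boxes}. Define $n'$ and $D$ by
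\[
n' + 1 = (\ell+1)2^{24\ell}(n+1), \qquad D = c_{\ell-1}(n'+1) = c_\ell(n+1) .
\]
Let $L_Q \subseteq Q$ be the compact set provided by the induction hypothesis for $\dot K$ and $n'$. We may assume that $e \in L_Q$. Choose a compact set $K' \subseteq G$ mapping onto $L_Q$, and a compact symmetric neighbourhood $K_1$ of $K \cup K' \cup \{e\}$. Put $E_R = E(K_1,R)$.

We show that $L = E_R^8$ works for some $R \in \NN$. Suppose not. Then for each $R$ there are a compact $G$-space $X_R$ of dimension at most $n$ and an $E_R^8$-long open cover $\cV_R$ of $X_R$ without a $K$-separated refinement with $D$ colours.

Consider the bounded sequences $(f_R)_R$ with $f_R \in \cont(X_R)$ such that
\[
\lim_{g \to e} \sup_R \|g \cdot f_R - f_R\| = 0
\quad \text{and} \quad
\lim_{R \to \infty} \|b \cdot f_R - f_R\| = 0 \text{ for all } b \in N .
\]
By the first condition, the second limit is uniform on compact subsets of $N$. Let $\cA$ be the quotient of this C*-algebra by the sequences tending to zero in norm. It is unital and commutative, and $Q$ acts continuously on it.

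\begin{claim}
Every finite subset of $\cA$ lies in a separable unital $Q$-invariant C*-subalgebra $\cont(Y)$ with $\dim Y \leq n'$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\cF \subseteq \cA$ be finite and $\veps > 0$. We first construct finitely many positive elements $e_{l,j} \in \cA$, with $0 \leq l \leq n'$, such that
\begin{enumerate}
\item[(a)] $\max_{l,j} e_{l,j} = 1$, and $e_{l,j}e_{l,j'} = 0$ for $j \neq j'$, and
\item[(b)] every element of $\cF$ varies by at most $2\veps$ on each set $\{e_{l,j} > 0\}$.
\end{enumerate}
Represent $\cF$ by a sequence of maps $f_R \colon X_R \to \CC^{\cF}$ with values in a fixed compact set. Cover this set by finitely many open balls $W_j$ of radius $\veps$ for the maximum norm. Choose $\delta > 0$ such that the $\delta$-ball around each of its points lies in some $W_j$.

Take $K_0$ as in the second part of Lemma~\ref{lem:boxes}, so small that the elements of $K_0^8$ move every $f_R$ by less than $\delta/2$. By \eqref{eq:box-powers}, for each fixed $r$ the cover $\{f_R^{-1}(W_j)\}_j$ is $E(K_0,r)^8$-long for all large $R$. Hence the same holds with $r = r(R)$ for some sequence $r(R) \to \infty$. For large $R$, Proposition~\ref{prop:packing} gives an $E(K_0,r(R))^2$-separated refinement with $n'+1$ colours.

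Assign to each tube of this refinement an index $j$ such that it lies in $f_R^{-1}(W_j)$. With the functions of Remark~\ref{rem:enlarge}, let $u_{R,l,j}$ be the maximum of those that have colour $l$ and index $j$, or zero if there are none. Choose $\theta_0$ supported in $K_0$ with $\theta_0(e) = 1$. By \eqref{eq:spread-invariance}, the functions $u_{R,l,j}^{\theta_0,r(R)}$ define an element $e_{l,j} \in \cA$. Properties (a) and (b) follow from \eqref{eq:spread-support}.

Now start from the given finite set and build an increasing sequence of countable unital $*$-subalgebras over $\QQ(i)$. At each stage, adjoin the translates under a countable dense subgroup of $Q$, and elements $e_{l,j}$ as above for all finite subsets of the previous stage and all rational $\veps > 0$. The closure of the union is a separable $Q$-invariant algebra $\cont(Y)$. Every open cover of $Y$ is refined by one of the covers $\{e_{l,j} > 0\}_{l,j}$, and these have multiplicity at most $n'+1$.
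\end{proof}

By Proposition~\ref{prop:packing} and the first part of Lemma~\ref{lem:boxes}, each $\cV_R$ has an $E_R^2$-separated refinement $(C_{R,i})_i$ with $M$ colours, where $M$ does not depend on $R$. The number $M$ may be much larger than $D$. With the functions of Remark~\ref{rem:enlarge}, let $u_{R,m}$ be the maximum of those of colour $m$. Choose $\theta$ supported in $K_1$ and equal to $1$ on $K'$. Then $h_{R,m} = u_{R,m}^{\theta,R}$ defines an element $h_m \in \cA$. Let $\cont(Y)$ be given by the claim for $h_1, \dots, h_M$.

By \eqref{eq:spread-support}, we have $\max_m \min_{g \in \Sigma} g^{-1} \cdot h_m = 1$ for every non-empty finite $\Sigma \subseteq K'$. As there are only finitely many $m$, it follows that for each $y \in Y$ some $h_m$ equals $1$ on all of $L_Qy$. So the cover of $Y$ by the sets $\{h_m > 0\}$ is $L_Q$-long. By the induction hypothesis it has a $\dot K$-separated refinement with $D$ colours, which by Remark~\ref{rem:enlarge} consists of the supports of functions $w_j \in \cont(Y)$ with $\max_j w_j = 1$. For each $j$ there are $m(j)$ and $t_j > 0$ with $h_{m(j)} \geq t_j w_j$.

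Represent $w_j$ by real valued functions $w_{R,j}$, and put $C'_{R,j} = \{w_{R,j} \geq 1/2\} \subseteq X_R$. For all large $R$ the following statements hold.
\begin{itemize}
\item The sets $C'_{R,j}$ cover $X_R$.
\item If $j \neq j'$ have the same colour, then $KC'_{R,j} \cap KC'_{R,j'} = \emptyset$. Indeed, $\|(g \cdot w_{R,j})(g' \cdot w_{R,j'})\| \to 0$ for all $g, g' \in K$, and the convergence is uniform by equicontinuity.
\item The function $h_{R,m(j)}$ is positive on $C'_{R,j}$. So by \eqref{eq:spread-support}, $C'_{R,j}$ is covered by the sets $E_RC_{R,i}$ with $i$ of colour $m(j)$.
\end{itemize}
Consider the compact sets $C'_{R,j} \cap E_RC_{R,i}$, where $i$ has colour $m(j)$, and give each of them the colour of $j$. They cover $X_R$. The $K$-tube over such a set lies in $E_R^2C_{R,i}$, hence in a member of $\cV_R$. Two tubes of the same colour are disjoint: this follows from the second statement if $j \neq j'$, and from $E_R^2$-separation if $j = j'$ and $i \neq i'$. We have found a $K$-separated refinement of $\cV_R$ with $D$ colours, which is a contradiction.
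\end{proof}

\section{F{\o}lner partitions of unity}

From now on we fix a continuous proper length function $|\cdot|$ on $G$, that is, the distance to $e$ in a proper compatible one-sided invariant metric \cite{Str74}. Put $G_{\leq r} = \{g \mid |g| \leq r\}$. A function $f$ on a $G$-space is called \emph{$\eta$-F{\o}lner} if $|f(gy) - f(y)| \leq \eta|g|$ for all $g$ and $y$. This is a quantitative variant of the notion in \cite[Section~5]{EFR23}.

\begin{proposition}\label{prop:partition}
Let $G$ be a Lie group of polycyclic type with $\ell(G) \leq \ell$. For all $n \geq 0$ and $\eta > 0$ there is a compact $L \subseteq G$ with the following property. For every $L$-long open cover $\cV$ of a compact $G$-space $X$ with $\dim X \leq n$, there are finitely many continuous $\eta$-F{\o}lner functions $f_i \colon X \to [0,1]$, labelled by $c_\ell(n+1)$ colours, such that
\begin{enumerate}
\item $\sum_i f_i^2 = 1$,
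\item each $f_i$ is supported in a member of $\cV$, and
\item distinct functions of the same colour have disjoint supports.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $D = c_\ell(n+1)$ and $r = \sqrt{2D}/\eta$, and apply Theorem~\ref{thm:covering} to $K = G_{\leq r}$. With $u_i$ as in Remark~\ref{rem:enlarge}, let
\[
h_i(y) = \max_{g \in G} \big(1 - |g|/r\big)_+ \, u_i(g^{-1}y) .
\]
The functions $h_i$ are $1/r$-F{\o}lner and satisfy (2) and (3). The vector $h(y) = (h_i(y))_i$ has Euclidean norm at least $1$ and at most $D$ non-zero entries. So $\|h(gy) - h(y)\|_2 \leq \eta|g|$. Radial projection onto the unit sphere is $1$-Lipschitz outside the open unit ball, and we can take $f_i = h_i/\|h\|_2$.
\end{proof}

\section{Nuclear dimension estimates from long covers}

In the next two subsections, $X$ is a compact $G$-space, $A$ is a $G$-$\cont(X)$-algebra and $B = A \rtimes G$. For an orbit $O \subseteq X$ we write $B_O = A_O \rtimes G$.

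\subsection{Localisation near an orbit}

Orbits need not be locally closed, so $B_O$ need not be a subquotient of $B$. The next two lemmas show that compact pieces of an orbit can nevertheless be treated like closed invariant sets.

\begin{lemma}\label{lem:localisation}
Let $P \subseteq O$ be compact, and let $\chi \in \contc(O)$ equal $1$ on $P$. If $b \in B$ and $\|\chi\pi_O(b)\| < t$, then there is an open neighbourhood $V$ of $P$ in $X$ such that $\|fb\| < t$ for every $f \in \cont(X)$ with $\|f\| \leq 1$ and $\supp f \subseteq V$.
\end{lemma}

\begin{proof}
Choose continuous functions $u_k \colon X \to [0,1]$, equal to $1$ near $P$, with $u_ku_{k+1} = u_{k+1}$ and $\bigcap_k \supp u_k = P$. It suffices to show that $\|u_kb\| < t$ for some $k$. If not, there are states $\tau_k$ on $B$ with $\tau_k(u_kbb^*u_k) \geq t^2$. Let $\tau$ be a weak$^*$ cluster point of the functionals $\tau_k(u_k \cdot u_k)$. Then $\|\tau\| \leq 1$, $\tau(bb^*) \geq t^2$ and $\tau(u_k \cdot u_k) = \tau$ for all $k$.

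Let $\rho$ be the GNS representation of $\tau$, with cyclic vector $\xi$, and consider the spectral measure of the associated representation of $\cont(X)$. Since $\xi$ is fixed by every $u_k$, it lies in the range of the spectral projection of $P$. The spectral projection of the invariant Borel set $O$ commutes with $\rho(B)$ and fixes $\xi$, so it is the identity.

The inclusion $O \to X$ is a Borel isomorphism onto its image. So the Borel functional calculus gives a non-degenerate covariant representation of $\conto(O)$. It commutes with the representation of $A$, and the two agree on $\cont(X)$. Together they define a representation $\rho_O$ of $B_O$ with $\rho = \rho_O \circ \pi_O$ and $\rho_O(\chi)\xi = \xi$. Therefore $t \leq \|\rho(b)^*\xi\| \leq \|\chi\pi_O(b)\|$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:lifting}
Let $p, \chi \in \contc(O)$ and $v \in \cont(X)$ take values in $[0,1]$, with $\chi = v = 1$ on $\supp p$. Then
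\[
\cD = \{ c \in \ol{vBv} \mid \chi\pi_O(c) = \pi_O(c)\chi \in \ol{pB_Op} \}
\]
is a C*-algebra, and $\kappa(c) = \chi\pi_O(c)$ defines a surjective $*$-homomorphism $\cD \to \ol{pB_Op}$. Moreover, let $w \in u\,\contc(G,A_O)\,u$, where $u \in \contc(O)$ is supported in $\{p > 0\}$. Then $w = \kappa(c)$ for some $c \in \cD \cap \contc(G,A)$ with $\supp c \subseteq \supp w$ and $\|c\|_1 \leq 2\|w\|_1$.
\end{lemma}

\begin{proof}
The function $\chi$ acts as a unit on $\ol{pB_Op}$. So for $c, c' \in \cD$ we have
\[
\chi\pi_O(cc') = \kappa(c)\chi\pi_O(c') = \kappa(c)\kappa(c') ,
\]
and likewise $\pi_O(cc')\chi = \kappa(c)\kappa(c')$. Hence $\cD$ is a C*-algebra and $\kappa$ is a $*$-homomorphism.

Given $w$, let $P = \supp\chi \cup (\supp w)(\supp\chi)$. This is a compact subset of $O$, so the restrictions of $A$ and $A_O$ to $P$ agree. By the Bartle--Graves theorem, the quotient map from $A$ onto this restriction has a continuous, not necessarily linear, section $\sigma$ with $\|\sigma(a)\| \leq 2\|a\|$. Put $c'(g) = \sigma(w(g)|_P)$. By \eqref{eq:multiplier} we have $\chi\pi_O(c') = w = \pi_O(c')\chi$, and $c = vc'v$ has the required properties. The elements $w$ of this form are dense in $\ol{pB_Op}$, so $\kappa$ is surjective.
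\end{proof}

\subsection{Reduction to stabilisers}

\begin{theorem}\label{thm:estimate}
Let $G$ be a Lie group of polycyclic type with $\ell(G) \leq \ell$, let $X$ be a compact $G$-space and let $A$ be a $G$-$\cont(X)$-algebra. Assume that $\dimnuc(A_x \rtimes H) \leq d$ for all $x \in X$ and all closed subgroups $H \leq G_x$. Then
\[
\dimnuc(A \rtimes G) + 1 \leq c_\ell^2 \, (\dim G + 1)(\dim X + 1)(d+1) .
\]
\end{theorem}

\begin{proof}
We may assume that $\dim X < \infty$. Put $D_0 = c_\ell(\dim G + 1)$ and $D = c_\ell(\dim X + 1)$. Let $\veps > 0$, and let $\cF \subseteq \contc(G,A)$ be a finite set of elements with $\|b\|_1 \leq 1$, supported in a compact set $K_0$. Choose $\eta_0 \in (0,1]$ with $\eta_0|g| \leq \veps$ for $g \in K_0$. Let $L_0$ be given by Proposition~\ref{prop:partition} for $\eta_0$ and $n = \dim G$, and choose $R$ with $|g| < R$ for all $g \in L_0$.

\medskip\noindent\textbf{Step 1}.
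We construct a finite list of approximations that will serve for all orbits.

Let $\cC(G)$ be the compact space of closed subsets of $G$ with the Chabauty topology, and put
\begin{align*}
\Omega &= \{(x,H) \in X \times \cC(G) \mid H \text{ is a closed subgroup of } G_x\} , \\
Z &= \{(x,H,gH) \mid (x,H) \in \Omega,\ g \in G\} \subseteq \Omega \times (\cC(G) \setminus \{\emptyset\}) .
\end{align*}
The space $\Omega$ is compact. If cosets $g_kH_k$ converge to a non-empty set, then their representatives can be chosen to converge. It follows that $Z$ is locally compact, that the map $Z \to X$ given by $(x,H,gH) \mapsto gx$ is continuous, and that the fibre of $Z \to \Omega$ over $(x,H)$ is homeomorphic to $G/H$. Let $G$ act on the last coordinate of $Z$. Then $B_Z = A_Z \rtimes G$ is a $\cont(\Omega)$-algebra with fibres $A_{G/H} \rtimes G$. By Section~\ref{sec:fields}, these have nuclear dimension at most $d$.

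Let $\cQ$ be the set of $1$-F{\o}lner functions $G \to [0,1]$ supported in $G_{\leq R+1}$. It is norm compact by the Arzel\`a--Ascoli theorem. So there is a finite set $\cQ_0$ of continuous compactly supported functions $G \to [0,1]$ such that every $q' \in \cQ$ satisfies $q' - \veps \leq q \leq q'$ for some $q \in \cQ_0$. Each $q \in \cQ_0$ defines a function $p_q \in \contc(Z)$ by $p_q(x,H,gH) = \max_{gH} q$.

Fix $q \in \cQ_0$ and $\omega \in \Omega$. The image of $\ol{p_qB_Zp_q}$ in the fibre at $\omega$ is a hereditary subalgebra, so it has nuclear dimension at most $d$. In this image, approximate the elements $(p_q\pi_Z(b)p_q)_\omega$, $b \in \cF$, to within $\veps$, and lift the order zero maps to $\ol{p_qB_Zp_q}$ by Lemma~\ref{lem:order-zero}(1). As in \cite{Car11}, upper semicontinuity shows that the approximation remains valid in a neighbourhood of $\omega$.

By compactness of $\Omega$, we obtain a finite list, indexed by $s$, of functions $q_s \in \cQ_0$, finite dimensional algebras $F_s = \bigoplus_{j=0}^d F_s^{(j)}$, c.p.c.\ maps $\psi_s \colon B \to F_s$ and c.p.c.\ order zero maps $\vphi_s^{(j)} \colon F_s^{(j)} \to \ol{p_{q_s}B_Zp_{q_s}}$ with the following property. For all $\omega \in \Omega$ and $q \in \cQ_0$ there is $s$ with $q_s = q$ such that $\vphi_s = \sum_j \vphi_s^{(j)}$ satisfies
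\begin{equation}\label{eq:list}
\big\| \big( \vphi_s\psi_s(b) - p_q\pi_Z(b)p_q \big)_\omega \big\| < \veps \qquad \text{for all } b \in \cF .
\end{equation}

\medskip\noindent\textbf{Step 2}.
We fix the remaining constants.

Choose $\delta > 0$ as in Lemma~\ref{lem:order-zero}(2) for $\veps$ and all the algebras $F_s^{(j)}$. For each matrix unit $e$ of $F_s^{(j)}$, choose $w_{s,e} \in u\,\contc(G,A_Z)\,u$ with $\|w_{s,e} - \vphi_s^{(j)}(e)\| < \delta/3$, where $u \in \contc(Z)$ is supported in $\{p_{q_s} > 0\}$. These finitely many elements are supported in a compact set $K_1 \subseteq G$ and satisfy $\|w_{s,e}\|_1 \leq M$ for some $M$. Choose $\eta \in (0,\eta_0]$ with $2M\eta|g| \leq \delta/3$ for $g \in K_1$. Let $L$ be given by Proposition~\ref{prop:partition} for $\eta$ and $n = \dim X$. We may assume that $e \in L$.

\medskip\noindent\textbf{Step 3}.
For each $x \in X$ we construct an approximation near $Lx$.

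Let $O = Gx$, and choose $\chi_0 \in \contc(O)$ with values in $[0,1]$ and equal to $1$ on $Lx$. The one-point compactification $O^+$ has dimension at most $\dim G$. The sets $\{gy \mid |g| < R\}$ with $y \in O$, together with $O^+ \setminus \supp\chi_0$, form an $L_0$-long open cover of it. Apply Proposition~\ref{prop:partition} and discard the functions that are supported in $O^+ \setminus \supp\chi_0$. We are left with finitely many $\eta_0$-F{\o}lner functions $p'_\iota$ on $O$, indexed by a set $I_x$ and labelled by $D_0$ colours. They satisfy $\sum_\iota (p'_\iota)^2 = 1$ on $\supp\chi_0$, and $\supp p'_\iota \subseteq G_{\leq R}\,y_\iota$ for some $y_\iota \in O$.

The function $q'(g) = \min\{p'_\iota(gy_\iota), (R+1-|g|)_+\}$ belongs to $\cQ$, and its maximum over $gG_{y_\iota}$ is $p'_\iota(gy_\iota)$. Choose $q \in \cQ_0$ with $q' - \veps \leq q \leq q'$. Identify the fibre of $Z$ over $\omega_\iota = (y_\iota, G_{y_\iota})$ with $O$, and let $p_\iota$ be the restriction of $p_q$ to it. Then $p'_\iota - \veps \leq p_\iota \leq p'_\iota$. Let $s(\iota)$ be an index satisfying \eqref{eq:list} for $\omega_\iota$ and $q$. Evaluating $\vphi_{s(\iota)}^{(j)}$ at $\omega_\iota$ gives c.p.c.\ order zero maps $\bar\vphi_\iota^{(j)}$ into $\ol{p_\iota B_O p_\iota}$, whose sum over $j$ we denote by $\bar\vphi_\iota$.

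Indices of the same colour give orthogonal hereditary subalgebras, so \eqref{eq:list} yields
\[
\Big\| \sum_\iota \big( \bar\vphi_\iota\psi_{s(\iota)}(b) - p_\iota\pi_O(b)p_\iota \big) \Big\| \leq D_0\veps \qquad \text{for } b \in \cF .
\]
For $y \in \supp\chi_0$ and $g \in K_0$ we have $|p_\iota(y)p_\iota(g^{-1}y) - p'_\iota(y)^2| \leq 3\veps$, and the left-hand side vanishes for all but at most $D_0$ indices $\iota$. With \eqref{eq:multiplier} we obtain
\begin{equation}\label{eq:orbit}
\Big\| \chi_0 \Big( \sum_\iota \bar\vphi_\iota\psi_{s(\iota)}(b) - \pi_O(b) \Big) \Big\| \leq 4D_0\veps \qquad \text{for } b \in \cF .
\end{equation}

Choose $\chi \in \contc(O)$ equal to $1$ on the supports of $\chi_0$ and of all $p_\iota$. Choose $v_\iota \in \cont(X)$ equal to $1$ on $\supp p_\iota$, such that $v_\iota v_{\iota'} = 0$ for distinct indices of the same colour. We take all these functions with values in $[0,1]$. By Lemmas~\ref{lem:lifting} and~\ref{lem:order-zero}(1), the maps $\bar\vphi_\iota^{(j)}$ lift along $\kappa$ to c.p.c.\ order zero maps
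\[
\vphi_{x,\iota}^{(j)} \colon F_{s(\iota)}^{(j)} \to \ol{v_\iota B v_\iota} .
\]
Denote their sum over $j$ by $\vphi_{x,\iota}$. By Lemma~\ref{lem:lifting}, the value of $w_{s(\iota),e}$ at $\omega_\iota$ lifts to an element $c_{\iota,e} \in \contc(G,A)$ supported in $K_1$ with $\|c_{\iota,e}\|_1 \leq 2M$. The difference $z = \vphi_{x,\iota}^{(j)}(e) - c_{\iota,e}$ satisfies $\|\chi\pi_O(z)\| = \|\chi\pi_O(z^*)\| < \delta/3$.

Apply Lemma~\ref{lem:localisation}, with $P = Lx$, to these finitely many elements $z$ and $z^*$, and to the elements $\sum_\iota \vphi_{x,\iota}\psi_{s(\iota)}(b) - b$, using \eqref{eq:orbit}. We obtain an open neighbourhood $V_x$ of $Lx$ in $X$ such that every continuous $\eta$-F{\o}lner function $f \colon X \to [0,1]$ supported in $V_x$ satisfies
\begin{gather}
\Big\| f \Big( \sum_{\iota \in I_x} \vphi_{x,\iota}\psi_{s(\iota)}(b) - b \Big) \Big\| < 5D_0\veps \qquad \text{for } b \in \cF , \label{eq:local-approximation} \\
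\|[f, \vphi_{x,\iota}^{(j)}(e)]\| \leq \|fz\| + \|zf\| + \|[f, c_{\iota,e}]\| \leq \delta . \label{eq:local-commutator}
\end{gather}
The bound $\|[f, c_{\iota,e}]\| \leq \delta/3$ used here follows from \eqref{eq:multiplier} and the choice of $\eta$.

\medskip\noindent\textbf{Step 4}.
We assemble the local approximations.

The cover $\{V_x\}_{x \in X}$ is $L$-long. Let $(f_i)_i$ be the $\eta$-F{\o}lner functions with $D$ colours provided by Proposition~\ref{prop:partition}, say with $\supp f_i \subseteq V_{x(i)}$. Since $|\sum_i f_i(y)f_i(g^{-1}y) - 1| \leq D\veps$ for $g \in K_0$, we have $\|\sum_i f_ibf_i - b\| \leq D\veps$ for $b \in \cF$. Define
\[
F = \bigoplus_i \bigoplus_{\iota \in I_{x(i)}} F_{s(\iota)} , \qquad
\psi = \bigoplus_{i,\iota} \psi_{s(\iota)} , \qquad
\vphi = \sum_{i,\iota} f_i \, \vphi_{x(i),\iota}(\cdot) \, f_i .
\]
The map $\psi \colon B \to F$ is c.p.c. By \eqref{eq:local-approximation} and orthogonality within each colour,
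\[
\|\vphi\psi(b) - b\| \leq (5DD_0 + D)\veps \qquad \text{for } b \in \cF .
\]

By \eqref{eq:local-commutator} and the choice of $\delta$, each map $f_i\vphi_{x(i),\iota}^{(j)}(\cdot)f_i$ is within $\veps$ of a c.p.c.\ order zero map into $\ol{f_iv_\iota B v_\iota f_i}$. If we fix the colours of $i$ and $\iota$, these hereditary subalgebras are pairwise orthogonal. So for each choice of the two colours and of $j$, the perturbed maps add up to a c.p.c.\ order zero map. Altogether $\vphi$ is within $DD_0(d+1)\veps$ of a sum of $DD_0(d+1)$ such maps, defined on complementary ideals of $F$. Since $\veps$ was arbitrary, the theorem follows.
\end{proof}

\subsection{The contribution of the stabilisers}

An \emph{elementary} C*-algebra is the algebra $\cK$ of compact operators on some separable Hilbert space. For every action of a group $H$ on $\cK$ there is a Borel $2$-cocycle $\sigma$ with $\cK \rtimes H \cong \cK \otimes \Cstar(H,\sigma)$. We use the following theorem of Eckhardt and Wu \cite[Theorem~A]{EW24}: the group C*-algebra of a virtually polycyclic group has nuclear dimension bounded in terms of the Hirsch length.

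\begin{proposition}\label{prop:stabilisers}
For all $m, h \geq 0$ there is $d(m,h) < \infty$ such that $\dimnuc(\cK \rtimes H) \leq d(m,h)$ for every action on an elementary C*-algebra of a Lie group $H$ of polycyclic type with $\dim H \leq m$ and $h(H) \leq h$.
\end{proposition}

\begin{proof}
We use induction on $m$, for all $h$ at once. Let $m = 0$, so that $H$ is virtually polycyclic. The group $\mathrm{H}_2(H;\ZZ)$ is finitely generated. Its rank is at most $\binom{h}{2}$, by transfer to a poly-$\ZZ$ subgroup of finite index and the Wang sequence. By the universal coefficient theorem there is a central extension $\tilde H$ of $H$ by $\mathrm{H}_2(H;\ZZ)$ such that every class in $\mathrm{H}^2(H;\TT)$ is the image of the extension class under a character. So every $\Cstar(H,\sigma)$ is a quotient of $\Cstar(\tilde H)$. The theorem of Eckhardt and Wu applies to $\tilde H$, whose Hirsch length is at most $h + \binom{h}{2}$.

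Now let $\dim H = m \geq 1$, and let $N \leq H$ be as in Lemma~\ref{lem:structure}(1). By the decomposition and stabilisation theorems of Packer and Raeburn \cite[Theorems~4.1 and~3.4]{PR89}, the algebra $\cK \rtimes H$ is stably isomorphic to $A \rtimes (H/N)$ for an action of $H/N$ on the stabilisation $A$ of $\cK \rtimes N \cong \cK \otimes \Cstar(N,\sigma)$.

If $N$ is compact, then $\Cstar(N,\sigma)$ is a direct sum of matrix algebras. If $N$ is a vector group, then $\sigma$ is cohomologous to the exponential of an alternating form. In that case the Stone--von Neumann theorem shows that $\Cstar(N,\sigma)$ is the tensor product of an elementary algebra and $\conto(\RR^k)$ for some $k \leq m$.

In both cases the spectrum $Y$ of $A$ is Hausdorff and of dimension at most $m$. Thus $A$ is an $(H/N)$-$\cont(Y^+)$-algebra whose fibres are elementary or zero. By Lemma~\ref{lem:structure}(2), every closed subgroup $H' \leq H/N$ has polycyclic type, with $\dim H' \leq m-1$ and $h(H') \leq h+m$. Theorem~\ref{thm:estimate} and the induction hypothesis give
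\[
\dimnuc(\cK \rtimes H) + 1 \leq c_{m+h}^2 \, m \, (m+1) \big(d(m-1,h+m) + 1\big) . \qedhere
\]
\end{proof}

We can now prove the main theorem in its general form.

\begin{theorem}\label{thm:general}
For every $\ell$ there is a constant $C_\ell$ with the following property. Let $G$ be a Lie group of polycyclic type with $\ell(G) \leq \ell$, acting on a separable continuous trace C*-algebra $A$ with spectrum $X$. Then
\[
\dimnuc(A \rtimes G) + 1 \leq C_\ell \, (\dim X + 1) .
\]
\end{theorem}

\begin{proof}
Regard $A$ as a $G$-$\cont(X^+)$-algebra. Its fibres are elementary or zero. By Lemma~\ref{lem:structure}(2) and Proposition~\ref{prop:stabilisers}, the hypothesis of Theorem~\ref{thm:estimate} holds with $d = d(\ell,\ell)$.
\end{proof}

Theorem~\ref{thm:main} is the case $A = \conto(X)$, since an amenable Lie group with finitely many components has polycyclic type and $\ell(G) = \dim G$. By the stabilisation theorem of \cite{PR89}, Theorem~\ref{thm:general} also covers twisted crossed products of $\conto(X)$.

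\section{Boundary actions, classification and point sets}

We first prove the two corollaries stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:characterisation}]
One direction is Theorem~\ref{thm:main}. If $G$ is not amenable, it contains a discrete non-abelian free subgroup $\Gamma$ \cite[Theorem~3.8]{Pat88}. Then $\conto(G/\Gamma) \rtimes G$ is Morita equivalent to $\Cstar(\Gamma)$. So it is not nuclear and has infinite nuclear dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boundary}]
Let $\Gamma$ act diagonally on $G \times X$, and let $P$ act by right translation on the first factor. These actions are free and proper, and they commute. By Green's symmetric imprimitivity theorem \cite[Chapter~4]{Wil07}, the algebra $\conto(G/P \times X) \rtimes \Gamma$ is Morita equivalent to $\conto(\Gamma \backslash (G \times X)) \rtimes P$. The space $\Gamma \backslash (G \times X)$ is a locally trivial bundle over $\Gamma \backslash G$ with fibre $X$, so its dimension is at most $\dim G + \dim X$. The group $P$ is amenable and has finitely many components, and Theorem~\ref{thm:main} applies.
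\end{proof}

For simple crossed products, the large constant in Theorem~\ref{thm:main} disappears and the hypotheses of the classification programme are met.

\begin{corollary}
Let a Lie group $G$ of polycyclic type act on a finite dimensional locally compact space $X$. If $\conto(X) \rtimes G$ is simple and not elementary, then it absorbs the Jiang--Su algebra, has nuclear dimension at most one and satisfies the UCT.
\end{corollary}

\begin{proof}
Simple, separable, non-elementary C*-algebras of finite nuclear dimension absorb the Jiang--Su algebra \cite{Tik14} and have nuclear dimension at most one \cite{CE20}. So the first two assertions follow from Theorem~\ref{thm:general}. The UCT holds by \cite{Tu99}, since $G$ is amenable.
\end{proof}

Enstad, Favre and Raum proved finite nuclear dimension for the C*-algebra $\Cstar(\Lambda)$ of an aperiodic Delone set of finite local complexity in a connected Lie group of polynomial growth. Both aperiodicity and the growth condition can now be removed.

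\begin{corollary}
Let $\Lambda$ be a Delone set of finite local complexity in a connected amenable Lie group $G$. Then $\dimnuc \Cstar(\Lambda)$ is bounded by a constant depending only on $\dim G$.
\end{corollary}

\begin{proof}
By \cite[Section~7]{EFR23}, the hull $\Omega(\Lambda)$ has dimension at most $\dim G$, and $\Cstar(\Lambda)$ is stably isomorphic to $\cont(\Omega(\Lambda)) \rtimes G$. Apply Theorem~\ref{thm:main}.
\end{proof}

Corollary~\ref{cor:boundary} concerns particular amenable actions of groups that need not be amenable. Our induction requires a normal series of the acting group, and we do not know the answer to the following more general question.

\begin{problem}
Let a connected semisimple Lie group act amenably, with arbitrary stabilisers, on a finite dimensional locally compact space. Does the crossed product have finite nuclear dimension?
\end{problem}

{\small
\begin{thebibliography}{CJMST23}

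\bibitem[BLR08]{BLR08} A.~Bartels, W.~L\"uck and H.~Reich. Equivariant covers for hyperbolic groups. \emph{Geom. Topol.} 12 (2008).

\bibitem[BB17]{BB17} I.~Belti\c{t}\u{a} and D.~Belti\c{t}\u{a}. Topological aspects of group C*-algebras. arXiv:1707.05725.

\bibitem[CFW26]{CFW26} X.~Cao, X.~Fang and J.~Wu. Rokhlin dimension for actions of residually compact groups. arXiv:2601.15694.

\bibitem[Car11]{Car11} J.~R.~Carri\'on. Classification of a class of crossed product C*-algebras associated with residually finite groups. \emph{J. Funct. Anal.} 260 (2011).

\bibitem[CE20]{CE20} J.~Castillejos and S.~Evington. Nuclear dimension of simple stably projectionless C*-algebras. \emph{Anal. PDE} 13 (2020).

\bibitem[CJMST23]{CJMST23} C.~Conley, S.~Jackson, A.~Marks, B.~Seward and R.~Tucker-Drob. Borel asymptotic dimension and hyperfinite equivalence relations. \emph{Duke Math. J.} 172 (2023).

\bibitem[DKU98]{DKU98} A.~N.~Dranishnikov, J.~Keesling and V.~V.~Uspenskij. On the Higson corona of uniformly contractible spaces. \emph{Topology} 37 (1998).

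\bibitem[EW24]{EW24} C.~Eckhardt and J.~Wu. Nuclear dimension and virtually polycyclic groups. arXiv:2408.07223.

\bibitem[Eng78]{Eng78} R.~Engelking. \emph{Dimension Theory}. North-Holland, 1978.

\bibitem[EFR23]{EFR23} U.~Enstad, G.~Favre and S.~Raum. Free actions of polynomial growth Lie groups and classifiable C*-algebras. arXiv:2307.15013.

\bibitem[HSWW17]{HSWW17} I.~Hirshberg, G.~Szab\'o, W.~Winter and J.~Wu. Rokhlin dimension for flows. \emph{Comm. Math. Phys.} 353 (2017).

\bibitem[HW17]{HW17} I.~Hirshberg and J.~Wu. The nuclear dimension of C*-algebras associated to homeomorphisms. \emph{Adv. Math.} 304 (2017).

\bibitem[HW21]{HW21} I.~Hirshberg and J.~Wu. The nuclear dimension of C*-algebras associated to topological flows and orientable line foliations. \emph{Adv. Math.} 386 (2021).

\bibitem[HW23]{HW23} I.~Hirshberg and J.~Wu. Long thin covers and nuclear dimension. Preprint, 2023.

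\bibitem[KR17]{KR17} D.~Kasprowski and H.~R\"uping. Long and thin covers for flow spaces. \emph{Groups Geom. Dyn.} 11 (2017).

\bibitem[KW04]{KW04} E.~Kirchberg and W.~Winter. Covering dimension and quasidiagonality. \emph{Internat. J. Math.} 15 (2004).

\bibitem[PR89]{PR89} J.~A.~Packer and I.~Raeburn. Twisted crossed products of C*-algebras. \emph{Math. Proc. Cambridge Philos. Soc.} 106 (1989).

\bibitem[Pat88]{Pat88} A.~L.~T.~Paterson. \emph{Amenability}. American Mathematical Society, 1988.

\bibitem[Rag72]{Rag72} M.~S.~Raghunathan. \emph{Discrete Subgroups of Lie Groups}. Springer, 1972.

\bibitem[Seg83]{Seg83} D.~Segal. \emph{Polycyclic Groups}. Cambridge University Press, 1983.

\bibitem[Str74]{Str74} R.~A.~Struble. Metrics in locally compact groups. \emph{Compositio Math.} 28 (1974).

\bibitem[Tik14]{Tik14} A.~Tikuisis. Nuclear dimension, $\mathcal{Z}$-stability, and algebraic simplicity for stably projectionless C*-algebras. \emph{Math. Ann.} 358 (2014).

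\bibitem[Tu99]{Tu99} J.-L.~Tu. La conjecture de Baum--Connes pour les feuilletages moyennables. \emph{K-Theory} 17 (1999).

\bibitem[Wil07]{Wil07} D.~P.~Williams. \emph{Crossed Products of C*-Algebras}. American Mathematical Society, 2007.

\bibitem[WZ10]{WZ10} W.~Winter and J.~Zacharias. The nuclear dimension of C*-algebras. \emph{Adv. Math.} 224 (2010).

\end{thebibliography}
}

\end{document}
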